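\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\E{\mathsf{E}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\fg{\mathfrak{g}}
\def\fsl{\mathfrak{sl}}
\def\balpha{\bm{\alpha}}
\def\bbeta{\bm{\beta}}
\def\e{\mathbf{e}}
\def\ep{\mathbf{e}_p}
\def\eps{\varepsilon}
\def\mand{\qquad\mbox{and}\qquad}

\begin{document}

\title[Character Sums Below the Square Root]{Double Character Sums Below the Square Root with Sparse Subsets of Intervals and Arbitrary Sets}
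\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Paley graph conjecture predicts a power saving in the sums $\sum_{s\in\cS}\sum_{t\in\cT}\chi(s+t)$ for all sets $\cS,\cT\subseteq\F_p$ whose sizes exceed a fixed power of $p$. It is open for sets of size $p^{1/2}$. We prove it for sets of size at least $p^{1/2-\eps^3/100}$ under the single assumption that one of them lies in an arithmetic progression of length $p^{1-\eps}$. This set may be very sparse in the progression, and the other set, the weights and the nontrivial character $\chi$ are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $p$ be a prime and let $\chi$ be a nontrivial multiplicative character of $\F_p$, with $\chi(0)=0$. For nonempty sets $\cS,\cT\subseteq\F_p$ of cardinalities $S$ and $T$ we consider the sums
$$
W_\chi(\cT,\cS;\balpha,\bbeta)=\sum_{s\in\cS}\sum_{t\in\cT}\alpha_s\beta_t\chi(s+t)
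$$
with complex weights $\balpha=(\alpha_s)$ and $\bbeta=(\beta_t)$. Suppose for the moment that
\begin{equation}\label{eq:weights}
\max_{s\in\cS}|\alpha_s|\le1\mand\max_{t\in\cT}|\beta_t|\le1.
\end{equation}
According to the \emph{Paley graph conjecture}, for each $\eps>0$ there is $\delta>0$ such that
\begin{equation}\label{eq:Paley}
W_\chi(\cT,\cS;\balpha,\bbeta)=O(STp^{-\delta})
\end{equation}
whenever $S,T\ge p^\eps$. The inequality of Vinogradov
\begin{equation}\label{eq:Vin}
|W_\chi(\cT,\cS;\balpha,\bbeta)|\le p^{1/2}\|\balpha\|_2\|\bbeta\|_2
\end{equation}
gives~\eqref{eq:Paley} for $ST\ge p^{1+\eps}$. Karatsuba~\cite{Kar} has shown that it suffices to have $p^{1/2+\eps}$ elements in one set and $p^\eps$ in the other.

For general sets with at most $p^{1/2}$ elements each, no bound of the form~\eqref{eq:Paley} is known. Following the work of Hanson and Petridis~\cite{HP}, Cochrane~\cite{Coch} has recently proved that the unweighted sum is strictly smaller than $ST$ in absolute value once $S,T\ge10p^{2/5}$. This shows that $\chi$ is not constant on $\cS+\cT$, but it does not give cancellation.

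The known cases of~\eqref{eq:Paley} below $p^{1/2}$ which are closest to ours are of two kinds. In the first kind, one of the sets has strong additive structure. Karatsuba~\cite{Kar}, Chang~\cite{Chang} and Shkredov and Shparlinski~\cite{ShkShp} take $\cT$ to be an interval and allow any $\cS$. Chang~\cite{Chang} and Schoen and Shkredov~\cite{SchShk} also treat sets with small doubling. These bounds can be applied to a subset of an interval through the weights, but only when the subset is rather dense.

In the second kind, the sets may be sparse, but \emph{both} must have small diameter. When each of them lies in an interval of length $p^{1/2}$, Friedlander and Iwaniec~\cite{FrIw} obtain~\eqref{eq:Paley} for $S,T\ge p^{11/24+\eps}$. Bourgain, Garaev, Konyagin and Shparlinski~\cite{BGKS} have reached the exponent $9/20$ for sums of this type.

Here we show that much less is needed. It is enough that \emph{one} set has diameter at most $p^{1-\eps}$, for some fixed $\eps>0$. Its density in the ambient interval can be close to $p^{-1/2}$, it need not have any additive structure, and the other set is unrestricted. We are not able to remove the condition on the diameter, so the conjecture itself remains open at the exponent $1/2$.

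\subsection{Main results}

As usual, $U\ll V$ and $U=O(V)$ mean that $|U|\le CV$ for a constant $C$. This constant, and the terms $o(1)$ as $p\to\infty$, may depend on the fixed parameters $\eps$, $k$, $\ell$, $r$ and $K$ only. An interval of length $X$ is a set of $X$ consecutive residues, in any position.

\begin{theorem}\label{thm:Paley}
Fix $\eps\in(0,1/2]$ and put $c=\eps^3/100$. Let $\cS,\cT\subseteq\F_p$ be sets of cardinalities
$$
S,T\ge p^{1/2-c},
$$
and suppose that $\cT$ is contained in an arithmetic progression with at most $p^{1-\eps}$ terms. Then for all weights satisfying~\eqref{eq:weights} we have
$$
W_\chi(\cT,\cS;\balpha,\bbeta)\ll STp^{-c}.
$$
\end{theorem}

We deduce this from an improvement of~\eqref{eq:Vin} for the sums over an interval and an arbitrary set that are studied in~\cite{ShkShp}. For an interval $\cI$, let $\Delta_\chi(\cI,\cS)$ be the least number such that
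$$
|W_\chi(\cI,\cS;\balpha,\bbeta)|^2\le\Delta_\chi(\cI,\cS)\,\|\balpha\|_2^2\,\|\bbeta\|_2^2
$$
for all complex weights. If $\cI$ has length $X$, then
\begin{equation}\label{eq:triv}
\Delta_\chi(\cI,\cS)\le\min\{SX,p\}.
\end{equation}

Our first bound is useful when $\cS$ is spread over many intervals of length $X$, or when its additive energy
$$
\E^+(\cS)=\#\{(s_1,s_2,s_3,s_4)\in\cS^4~:~s_1-s_2=s_3-s_4\}
$$
is small.

\begin{theorem}\label{thm:spread}
Let $k\ge2$ be a fixed integer and let $\cI$ be an interval of length $X\le p^{1-1/(2k-2)}$. Suppose that no interval of length $X$ contains more than $m$ elements of $\cS$. Then
$$
\Delta_\chi(\cI,\cS)\ll X+p^{1/2}S\min\left\{\frac{mp^{1/2}}{S^2},\ \frac{\E^+(\cS)p^{1/2}}{S^4}\right\}^{1/2k}.
$$
\end{theorem}

The second bound deals with the opposite situation.

\begin{theorem}\label{thm:cluster}
Let $r\ge2$ be a fixed integer and let $\cI$ be an interval of length $X\le p^{1-1/(2r-2)}$. Suppose that $\cS$ lies in some interval of length $X$. Then
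$$
\Delta_\chi(\cI,\cS)\le p^{1+o(1)}\left(p^{-1/2}+SXp^{-3/2+1/(2r-2)}\right)^{1/r}.
$$
\end{theorem}

With a large $r$, Theorem~\ref{thm:cluster} improves~\eqref{eq:Vin} by a power of $p$ whenever $X\le p^{1-\eps}$ and $SX\le p^{3/2-\eps}$. With $r=3$ and $X\le p^{1/2}$ it recovers the exponent $9/20$ of~\cite{BGKS}. Together, the two theorems cover every set.

\begin{theorem}\label{thm:general}
Let $k,r\ge2$ be fixed integers and let $\cI$ be an interval of length
$$
X\le\min\left\{p^{1-1/(2k-2)},\ p^{1-1/(2r-2)}\right\}.
$$
Then for any set $\cS\subseteq\F_p$ and any real $m\ge1$ we have
\begin{align*}
\Delta_\chi(\cI,\cS)\ll X&+p^{1/2}S\left(\frac{mp^{1/2}}{S^2}\right)^{1/2k}\\
&+p^{1+o(1)}\frac Sm\left(p^{-1/2}+mXp^{-3/2+1/(2r-2)}\right)^{1/r}.
\end{align*}
\end{theorem}

We record two choices of the parameters. The first is an uncertainty principle: if a function is supported on $p^{1/2}$ points, then its convolution with $\chi$ cannot concentrate on an interval of length $p^{1-\eps}$.

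\begin{cor}\label{cor:uncert}
Let $\ell\ge2$ be a fixed integer. If $X\le p^{1-1/\ell}$ and $S\le p^{1/2}$, then
$$
\Delta_\chi(\cI,\cS)\le p^{1-2\gamma+o(1)},\qquad\text{where}\quad\gamma=\frac1{4\ell(\ell+1)(\ell+4)}.
$$
\end{cor}

The second concerns the setting of Friedlander and Iwaniec, with the restriction on one of the two sets removed.

\begin{cor}\label{cor:sqrt}
If $X\le p^{1/2}$, then for any set $\cS\subseteq\F_p$ we have
$$
\Delta_\chi(\cI,\cS)\le S^{7/11}p^{29/44+o(1)}.
$$
In particular, \eqref{eq:Paley} holds if $S,T\ge p^{29/60+\eps}$ and $\cT$ lies in an interval of length at most $p^{1/2}$.
\end{cor}

The progression in Theorem~\ref{thm:Paley} can be replaced by any set $\cH$ of bounded doubling. In contrast with~\cite{Chang,SchShk}, the set of summation may be a very small part of $\cH$.

\begin{cor}\label{cor:doubling}
For any $\eps\in(0,1)$ and $K\ge1$ there is $\delta>0$ such that~\eqref{eq:Paley} holds whenever $S,T\ge p^{1/2-\delta}$ and $\cT$ is contained in a set $\cH\subseteq\F_p$ with
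$$
\#\cH\le p^{1-\eps}\mand\#(\cH+\cH)\le K\#\cH.
$$
\end{cor}

\begin{rem}
Suppose that $\E^+(\cS)\le S^{2+o(1)}$ and that $\cT$ lies in an interval of length $X=\lfloor p^{1-1/(2k-2)}\rfloor$. Then Theorem~\ref{thm:spread} gives~\eqref{eq:Paley} for
$$
S,T\ge p^{1/2-1/(4k+4)+\eps}.
$$
For large $k$ this is close to $X^{1/2}\approx p^{1/2-1/(4k-4)}$, the threshold that one would get by replacing $p$ with $X$ in~\eqref{eq:Vin}.
\end{rem}

\begin{rem}
Since $\cS$ is arbitrary and $\chi(st+a)=\chi(s)\chi(t+a/s)$ for $s\ne0$, Theorem~\ref{thm:Paley} also holds with $\chi(st+a)$ in place of $\chi(s+t)$, uniformly in $a\in\F_p^*$.
\end{rem}

The main point of the proof is a drop in the number of parameters. The correlation of $\chi(s+x)$ and $\chi(t+x)$ along $\cI$ depends on two variables $s$ and $t$. Bounds for complete sums in two variables leave room for about $p$ exceptional pairs, and this is the size of $\cS^2$ when $S=p^{1/2}$. After completion, however, the correlation becomes a short sum which depends only on $s-t$ and, through a linear phase, on the approximate position of $t$. Now there is room for only about $p^{1/2}$ exceptional differences. They can account for most of $\cS^2$ only if $\cS$ is concentrated in a few intervals of length $X$. In that case we pass to Fourier transforms and apply the Burgess method to sums of length $p/X$.

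\section{Background on Character Sums}

\subsection{Trigonometric polynomials}

We write $\e(z)=\exp(2\pi iz)$ and $\ep(z)=\e(z/p)$. The Gauss sum $\tau=\sum_{\xi\in\F_p}\overline\chi(\xi)\ep(\xi)$ satisfies
\begin{equation}\label{eq:Gauss}
|\tau|=p^{1/2}\mand\sum_{\xi\in\F_p}\overline\chi(\xi)\ep(\xi n)=\tau\chi(n),\quad n\in\F_p.
\end{equation}

For an integer $M$ with $1\le M\le p/2$ we put
$$
D_M(x)=\frac1M\sum_{h=1}^M\ep(hx).
$$
From $2z/\pi\le\sin z\le z$ for $0\le z\le\pi/2$ we get
\begin{equation}\label{eq:D lower}
|D_M(x)|\ge2/\pi\qquad\text{for }|x|\le p/(2M).
\end{equation}
We also have
\begin{equation}\label{eq:Fejer}
|D_M(x)|^2=\frac1M\sum_{|h|<M}w_h\ep(hx),\qquad w_h=1-\frac{|h|}M.
\end{equation}

Let $P(\vartheta)=\sum_na_n\e(n\vartheta)$, where $n$ runs over $L$ consecutive integers. By the Cauchy inequality,
\begin{equation}\label{eq:sup}
\max_{\vartheta\in\R}|P(\vartheta)|^2\le L\int_0^1|P(\vartheta)|^2d\vartheta.
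\end{equation}
The large sieve inequality, see~\cite[Theorem~7.7]{IwKow}, states that
\begin{equation}\label{eq:LS}
\sum_j|P(\vartheta_j)|^2\le(L+\eta^{-1})\int_0^1|P(\vartheta)|^2d\vartheta
\end{equation}
for any points $\vartheta_j$ which are $\eta$-separated modulo $1$.

Given an integer $X$ with $1\le X\le p/2$, we divide $\F_p$ into $\lceil p/X\rceil$ intervals whose lengths differ by at most one, and call them \emph{blocks}. Their lengths lie between $X/3$ and $X$, so an interval of length $X$ meets at most five blocks.

\begin{lemma}\label{lem:LS}
Let $X\le p/2$ and suppose that no interval of length $X$ contains more than $m$ elements of $\cS$. Then for $P$ as above,
$$
\sum_{t\in\cS}|P(-t/p)|^2\ll m\left(L+\frac pX\right)\int_0^1|P(\vartheta)|^2d\vartheta.
$$
\end{lemma}

\begin{proof}
Colour the blocks with three colours so that cyclically adjacent blocks get different colours. Then $\cS$ is a union of at most $3m$ sets, each of which meets blocks of one colour only and has at most one element in each block. For such a set the points $-t/p$ are $X/(3p)$-separated modulo $1$, and we apply~\eqref{eq:LS}.
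\end{proof}

\subsection{Correlations of hypergeometric sums}

For $u\in\F_p^*$ we define
$$
\kappa(u)=p^{-1/2}\sum_{y\in\F_p}\chi(1+y)\overline\chi(y)\ep(uy).
$$
We need the independence of the dilates of $\kappa$. It is an instance of the Goursat--Kolchin--Ribet argument of Katz~\cite[Section~1.8]{KatzESDE}, whose use for sums of products goes back to~\cite{FouMich} and is explained in~\cite{FKM}. We include the proof in the form required here.

\begin{lemma}\label{lem:prod}
We have $|\kappa(u)|\le2$ for $u\in\F_p^*$. Moreover, let $h_1,\ldots,h_{2k}\in\F_p^*$, and suppose that there is an index $j$ with $h_j\ne\pm h_i$ for all $i\ne j$. Then
$$
\left|\sum_{u\in\F_p^*}\prod_{i=1}^k\kappa(h_iu)\overline{\kappa(h_{k+i}u)}\right|\le4^kp^{1/2}.
$$
\end{lemma}

\begin{proof}
For $t\in\F_p^*$ let
$$
H(t)=\sum_{x_1,x_2\in\F_p^*}\overline\chi(x_1x_2/t)\,\ep(x_1+x_2-x_1x_2/t).
$$
Taking $t=-u$, summing over $x_2$ by~\eqref{eq:Gauss} and writing $x_1=uy$, we find that
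$$
H(-u)=\chi(-1)\tau p^{1/2}\kappa(u).
$$
Now $H$ is the hypergeometric sum of type $(2,1)$ attached to the disjoint lists of characters $(\mathbf1,\mathbf1)$ and $(\chi)$. By~\cite[Theorem~8.4.2]{KatzESDE} it is, up to sign, the trace function of a lisse sheaf on the multiplicative group $\mathbb G_m$ over $\F_p$ with the following properties:
\begin{itemize}
\item[(i)] it has rank $2$, is geometrically irreducible and is pure of weight~$2$;
\item[(ii)] it is tame at $0$, where the local monodromy is a single unipotent Jordan block;
\item[(iii)] the inertia group at $\infty$ acts as the sum of a tame character and a character of Swan conductor $1$.
\end{itemize}
After the substitution $t=-u$ and a Tate twist, we obtain a sheaf $\cF$ of weight $0$ with the same geometric properties. Its trace function is $\kappa$ times a constant of modulus $1$. In particular $|\kappa(u)|\le2$.

Let $V_i$ be the pullback of $\cF$ under $u\mapsto h_iu$ for $i\le k$, and the dual of this pullback for $i>k$. The product in the lemma is then the trace function of
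$$
V=V_1\otimes\cdots\otimes V_{2k}.
$$
We regard these sheaves as representations of the geometric fundamental group of $\mathbb G_m$, and claim that $V$ has no nonzero coinvariants.

Let $G$ be the Zariski closure of the image of this group in $\prod_i\mathrm{GL}(V_i)$. By~(i), $G$ is reductive, so the derived algebra $\fg$ of its Lie algebra is semisimple. The image of $G$ in $\mathrm{GL}(V_i)$ is reductive and, by~(ii), contains a nontrivial unipotent element. Hence it contains $\mathrm{SL}(V_i)$, and $\fg$ maps onto $\fsl(V_i)$. Therefore exactly one simple ideal $\fg_i$ of $\fg$ acts nontrivially on $V_i$. This ideal is stable under $G$, and the map $\fg_i\to\fsl(V_i)$ is an isomorphism of representations of $G$.

Suppose that $\fg_i=\fg_j$, so that $\fsl(V_i)\cong\fsl(V_j)$. On the wild inertia group at $\infty$, a character of Swan conductor $1$ agrees with an Artin--Schreier character $\cL(au)$ for some $a\in\overline{\F}_p^{\,*}$, and different values of $a$ give different characters; see~\cite[Section~8.5]{KatzGKM}. Let $a$ correspond to the wild character of $\cF$ in~(iii). Then wild inertia acts on $\fsl(V_i)$ through the three characters
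$$
\mathbf1,\qquad\cL(ah_iu),\qquad\cL(-ah_iu),
$$
and similarly on $\fsl(V_j)$. It follows that $h_i=\pm h_j$.

Thus, for the index $j$ in the statement, the ideal $\fg_j\cong\fsl_2$ acts trivially on every $V_i$ with $i\ne j$. As a representation of $\fg_j$, the space $V$ is then a sum of copies of the standard representation. This proves the claim.

Consequently, the only nonzero compactly supported cohomology group of $V$ is $H^1_c$. The sheaf $V$ has rank $4^k$, is tame at $0$, and has all slopes at $\infty$ at most $1$. The Grothendieck--Ogg--Shafarevich formula gives
$$
\dim H_c^1=\mathrm{Swan}_\infty(V)\le4^k.
$$
By the theorem of Deligne~\cite{Del}, the eigenvalues of Frobenius on $H^1_c$ have modulus at most $p^{1/2}$. The trace formula completes the proof.
\end{proof}

\subsection{Moments of short hypergeometric sums}

For $M\le p/2$ and $w_h$ as in~\eqref{eq:Fejer}, we put
\begin{equation}\label{eq:G}
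G_M(u,\vartheta)=\frac1M\sum_{0<|h|<M}w_h\kappa(hu)\e(h\vartheta),\qquad u\in\F_p^*,\ \vartheta\in\R.
\end{equation}

\begin{lemma}\label{lem:G}
For any fixed integer $k\ge1$ we have
$$
M\sum_{u\in\F_p^*}\int_0^1|G_M(u,\vartheta)|^{2k}d\vartheta\ll p^{1/2}+pM^{1-k}.
$$
\end{lemma}

\begin{proof}
After expanding the power and integrating, we are left with $O(M^{2k-1})$ tuples $(h_1,\ldots,h_{2k})$, namely those with
$$
h_1+\cdots+h_k=h_{k+1}+\cdots+h_{2k}.
$$
As $|h_i|<p/2$, the congruence $h_i\equiv\pm h_j\pmod p$ is equivalent to $|h_i|=|h_j|$. There are $O(M^k)$ tuples in which every absolute value occurs at least twice, and for each of them the sum over $u$ is $O(p)$. For all other tuples it is $O(p^{1/2})$ by Lemma~\ref{lem:prod}. Hence the left hand side is
$$
O\left(M^{1-2k}\left(M^{2k-1}p^{1/2}+M^kp\right)\right),
$$
as required.
\end{proof}

\subsection{Short mixed sums on average over an arbitrary set}

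For an integer $L\ge1$ and $\lambda\in\F_p$, let
$$
U_L(\lambda)=\frac1L\max_{\cJ,\vartheta}\left|\sum_{h\in\cJ}\chi(\lambda+h)\e(h\vartheta)\right|,
$$
where $\cJ$ runs over the intervals of integers inside $[1,L]$ and $\vartheta$ over $\R$. This quantity does not change if $\chi$ is replaced by $\overline\chi$.

The next lemma combines the Burgess method for mixed sums, as in~\cite{Bur,FrIw}, with the Fourier analytic count of Shao~\cite{Shao}, who has proved a mean value estimate of this type without the additive twist.

\begin{lemma}\label{lem:U}
Let $r\ge2$ be a fixed integer and let $1\le Z\le M\le p/2$ be integers. For any set $\cE\subseteq\F_p$ of cardinality $E\ge1$ we have
$$
\frac1E\sum_{\zeta\in\cE}U_M(\zeta)^2\le p^{o(1)}\left(\frac1p+\frac Z{EM}\right)^{1/r}\left(p^{1/2}+pZ^{1-r}\right)^{1/r}.
$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:U moment}
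\sum_{\lambda\in\F_p}U_Z(\lambda)^{2r}\le p^{o(1)}\left(p^{1/2}+pZ^{1-r}\right).
\end{equation}
Let $P_\lambda(\vartheta)=\sum_{z=1}^Z\chi(\lambda+z)\e(z\vartheta)$. A sum over a subinterval is the convolution of $P_\lambda$ with a Dirichlet kernel, whose $L^1$-norm is $O(\log p)$. Applying~\eqref{eq:sup} to $P_\lambda^r$, we get
$$
U_Z(\lambda)^{2r}\ll(\log p)^{2r}Z^{1-2r}\int_0^1|P_\lambda(\vartheta)|^{2r}d\vartheta.
$$
The integral is a sum over $O(Z^{2r-1})$ tuples $(z_1,\ldots,z_{2r})$. If some value occurs exactly once in a tuple, the corresponding sum over $\lambda$ is $O(p^{1/2})$ by the Weil bound~\cite[Corollary~11.24]{IwKow}. Each of the remaining $O(Z^r)$ tuples contributes at most $p$. This gives~\eqref{eq:U moment}.

Put $Y=\lfloor M/Z\rfloor$ and let $1\le y\le Y$. Each integer in $[1,M]$ has exactly $Z$ representations as $h+yz$ with $|h|<M$ and $1\le z\le Z$. For fixed $h$, the condition $h+yz\in\cJ$ restricts $z$ to an interval, and
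$$
\chi(\zeta+h+yz)=\chi(y)\chi\left(\frac{\zeta+h}y+z\right).
$$
Therefore
$$
U_M(\zeta)\le\frac1M\sum_{|h|<M}U_Z\left(\frac{\zeta+h}y\right),
$$
and by the Cauchy inequality
\begin{equation}\label{eq:shift}
U_M(\zeta)^2\le\frac2M\sum_{|h|<M}U_Z\left(\frac{\zeta+h}y\right)^2.
\end{equation}

Let $N=\lfloor p/(2M)\rfloor$ and $\varphi(x)=(N/p)|D_N(x)|^2$. Then $\varphi$ is nonnegative, its sum over $\F_p$ is $1$, and~\eqref{eq:D lower} shows that $\varphi(h)\gg1/M$ for $|h|<M$. Define
$$
f(x)=\sum_{\zeta\in\cE}\varphi(x-\zeta)\mand\nu(\lambda)=\frac1Y\sum_{y=1}^Yf(\lambda y).
$$
Summing~\eqref{eq:shift} over $\zeta\in\cE$ and averaging over $y$, we obtain
\begin{equation}\label{eq:nu}
\sum_{\zeta\in\cE}U_M(\zeta)^2\ll\sum_{\lambda\in\F_p}\nu(\lambda)U_Z(\lambda)^2.
\end{equation}

We have $0\le f\le1$, and both $f$ and $\nu$ have sum $E$ over $\F_p$. By~\eqref{eq:Fejer},
$$
f(x)=\sum_{|n|<N}c_n\ep(nx),
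$$
where $c_0=E/p$ and $p\sum_n|c_n|^2=\sum_xf(x)^2\le E$. Thus
$$
\nu(\lambda)=\frac Ep+\frac1Y\sum_{y=1}^Y\sum_{0<|n|<N}c_n\ep(ny\lambda).
$$
Here $0<|ny|<p/2$, so distinct products $ny$ are distinct and nonzero modulo $p$. By the divisor bound, each product occurs at most $p^{o(1)}$ times. The Parseval identity and the Cauchy inequality now give
\begin{equation}\label{eq:nu2}
\sum_{\lambda\in\F_p}\nu(\lambda)^2\le\frac{E^2}p+\frac{p^{1+o(1)}}{Y}\sum_n|c_n|^2\le p^{o(1)}E^2\left(\frac1p+\frac Z{EM}\right).
\end{equation}
By the H\"older inequality, the right hand side of~\eqref{eq:nu} is at most
$$
\left(\sum_{\lambda\in\F_p}\nu(\lambda)\right)^{1-2/r}\left(\sum_{\lambda\in\F_p}\nu(\lambda)^2\right)^{1/r}\left(\sum_{\lambda\in\F_p}U_Z(\lambda)^{2r}\right)^{1/r}.
$$
It remains to insert~\eqref{eq:U moment} and~\eqref{eq:nu2}.
\end{proof}

\section{Proofs of main results}

We may assume that $p$ is large. Translating $\cI$ and $\cS$ in opposite directions, we may also assume that $\cI=[1,X]$. In the first two proofs we take
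$$
M=\lfloor p/(2X)\rfloor,
$$
so that $p/(4X)\le M\le p/2$. By~\eqref{eq:D lower},
\begin{equation}\label{eq:D on I}
|D_M(x)|\ge2/\pi\qquad\text{for }|x|\le X.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:spread}}

Let $F(x)=\sum_{s\in\cS}\alpha_s\chi(s+x)$. By the Cauchy inequality and~\eqref{eq:D on I},
$$
|W_\chi(\cI,\cS;\balpha,\bbeta)|^2\ll\|\bbeta\|_2^2\,Q,\qquad Q=\sum_{x\in\F_p}|D_M(x)|^2|F(x)|^2.
$$
By~\eqref{eq:Fejer},
$$
Q=\frac1M\sum_{|h|<M}w_h\sum_{s,t\in\cS}\alpha_s\overline{\alpha_t}\,C(s,t,h),
$$
where
$$
C(s,t,h)=\sum_{x\in\F_p}\chi(s+x)\overline\chi(t+x)\ep(hx).
$$

The sum $C(s,t,0)$ equals $p-1$ if $s=t$ and $-1$ otherwise. So the terms with $h=0$ contribute a nonnegative amount not exceeding $p\|\balpha\|_2^2/M\ll X\|\balpha\|_2^2$. If $h\ne0$ then $|C(s,s,h)|=1$, and these terms contribute $O(\|\balpha\|_2^2)$. Finally, if $h\ne0$ and $s\ne t$, the substitution $x=(s-t)y-t$ gives
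$$
C(s,t,h)=p^{1/2}\ep(-ht)\kappa(h(s-t)).
$$
Recalling~\eqref{eq:G} and applying the Cauchy inequality in $(s,t)$, we conclude that
\begin{equation}\label{eq:Delta R}
\Delta_\chi(\cI,\cS)\ll X+p^{1/2}R^{1/2},\qquad R=\sum_{\substack{s,t\in\cS\\ s\ne t}}|G_M(s-t,-t/p)|^2.
\end{equation}

The condition on $X$ implies that $M^{k-1}\gg p^{1/2}$. Hence Lemma~\ref{lem:G} reads
\begin{equation}\label{eq:G final}
M\sum_{u\in\F_p^*}\int_0^1|G_M(u,\vartheta)|^{2k}d\vartheta\ll p^{1/2}.
\end{equation}
For each $u$, the function $G_M(u,\cdot)^k$ is a trigonometric polynomial whose frequencies lie among $2kM$ consecutive integers. From Lemma~\ref{lem:LS} and~\eqref{eq:G final} we get
$$
\sum_{\substack{s,t\in\cS\\ s\ne t}}|G_M(s-t,-t/p)|^{2k}\le\sum_{u\in\F_p^*}\sum_{t\in\cS}|G_M(u,-t/p)|^{2k}\ll mp^{1/2}.
$$
The H\"older inequality now yields
\begin{equation}\label{eq:R1}
R\ll S^{2-2/k}\left(mp^{1/2}\right)^{1/k}.
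\end{equation}

For the second bound, let $\rho(u)$ be the number of pairs $(s,t)\in\cS^2$ with $s-t=u$, and let $G^*(u)=\max_\vartheta|G_M(u,\vartheta)|$. By~\eqref{eq:sup} and~\eqref{eq:G final},
$$
\sum_{u\in\F_p^*}G^*(u)^{2k}\ll p^{1/2}.
$$
Since $\sum_u\rho(u)=S^2$ and $\sum_u\rho(u)^2=\E^+(\cS)$, the H\"older inequality gives
\begin{equation}\label{eq:R2}
R\le\sum_{u\in\F_p^*}\rho(u)G^*(u)^2\ll S^{2-4/k}\left(\E^+(\cS)p^{1/2}\right)^{1/k}.
\end{equation}
The theorem follows from~\eqref{eq:Delta R}, \eqref{eq:R1} and~\eqref{eq:R2}.

\subsection{Proof of Theorem~\ref{thm:cluster}}

Let $\cS\subseteq[v+1,v+X]$. By~\eqref{eq:D on I} we can write
$$
\alpha_s=a_sD_M(v-s)\mand\beta_x=b_xD_M(-x),
$$
where $\mathbf a=(a_s)_{s\in\cS}$ and $\mathbf b=(b_x)_{x\in\cI}$ satisfy $\|\mathbf a\|_2\ll\|\balpha\|_2$ and $\|\mathbf b\|_2\ll\|\bbeta\|_2$. Put
$$
A(\zeta)=\sum_{s\in\cS}a_s\ep(s\zeta)\mand B(\zeta)=\sum_{x\in\cI}b_x\ep(x\zeta).
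$$
Expanding $\chi(s+x)$ by~\eqref{eq:Gauss}, we have
$$
W_\chi(\cI,\cS;\balpha,\bbeta)=\frac1{\tau M^2}\sum_{\xi\in\F_p}\overline\chi(\xi)\sum_{h,h'=1}^M\ep(hv)A(\xi-h)B(\xi-h').
$$
We set $\zeta=\xi-h$ and $j=h-h'$. For fixed $\zeta$ and $j$, the variable $h$ runs over a subinterval of $[1,M]$, and it appears only in the factor $\overline\chi(\zeta+h)\ep(hv)$. Thus
$$
|W_\chi(\cI,\cS;\balpha,\bbeta)|\le\frac1{p^{1/2}M}\sum_{|j|<M}\sum_{\zeta\in\F_p}|A(\zeta)|\,|B(\zeta+j)|\,U_M(\zeta).
$$
Since $\sum_\zeta|B(\zeta)|^2=p\|\mathbf b\|_2^2$, the Cauchy inequality gives
\begin{equation}\label{eq:W AU}
|W_\chi(\cI,\cS;\balpha,\bbeta)|^2\ll\|\mathbf b\|_2^2\sum_{\zeta\in\F_p}|A(\zeta)|^2U_M(\zeta)^2.
\end{equation}

We now use the size of the support of $\mathbf a$. We have
$$
\max_{\zeta\in\F_p}|A(\zeta)|^2\le S\|\mathbf a\|_2^2\mand\sum_{\zeta\in\F_p}|A(\zeta)|^2=p\|\mathbf a\|_2^2.
$$
Let $\cE$ consist of $E=\lceil p/S\rceil$ points at which $U_M$ takes its largest values. Then the sum in~\eqref{eq:W AU} is at most $S\|\mathbf a\|_2^2\sum_{\zeta\in\cE}U_M(\zeta)^2$. As $SE\le2p$, we obtain
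$$
\Delta_\chi(\cI,\cS)\ll\frac pE\sum_{\zeta\in\cE}U_M(\zeta)^2.
$$

We apply Lemma~\ref{lem:U} with
$$
Z=\min\left\{M,\ \lceil p^{1/(2r-2)}\rceil\right\}.
$$
By the condition on $X$ we have $p^{1/(2r-2)}\ll Z\ll p^{1/(2r-2)}$, and so $pZ^{1-r}\ll p^{1/2}$. Also $EM\gg p^2/(SX)$. Therefore
$$
\Delta_\chi(\cI,\cS)\le p^{1+o(1)}\left(\left(\frac1p+\frac{SXZ}{p^2}\right)p^{1/2}\right)^{1/r},
$$
which is the desired bound.

\subsection{Proof of Theorem~\ref{thm:general}}

By duality, $\Delta_\chi(\cI,\cS)$ is the maximum of
$$
\sum_{s\in\cS}\left|\sum_{x\in\cI}\beta_x\chi(s+x)\right|^2
$$
over $\|\bbeta\|_2=1$. Hence for any partition $\cS=\bigcup_j\cS_j$ we have
\begin{equation}\label{eq:subadd}
\Delta_\chi(\cI,\cS)\le\sum_j\Delta_\chi(\cI,\cS_j).
\end{equation}

Let $\cS_1,\ldots,\cS_J$ be those intersections of $\cS$ with blocks which have more than $m$ elements, and let $\cS_0$ be the rest of $\cS$. An interval of length $X$ contains at most $5m$ elements of $\cS_0$. Since $\#\cS_0\le S$, Theorem~\ref{thm:spread} gives
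$$
\Delta_\chi(\cI,\cS_0)\ll X+p^{1/2}S^{1-1/k}\left(mp^{1/2}\right)^{1/2k}.
$$
For $j\ge1$ we use Theorem~\ref{thm:cluster} and the inequality $\#\cS_j/m>1$ to get
$$
\Delta_\chi(\cI,\cS_j)\le p^{1+o(1)}\frac{\#\cS_j}m\left(p^{-1/2}+mXp^{-3/2+1/(2r-2)}\right)^{1/r}.
$$
Adding these bounds in~\eqref{eq:subadd} completes the proof.

\subsection{Proofs of Corollaries~\ref{cor:uncert} and~\ref{cor:sqrt}}

For Corollary~\ref{cor:uncert} we apply Theorem~\ref{thm:general} with
$$
k=\lceil\ell/2\rceil+1,\qquad r=\ell+1,\qquad m=p^{1/2-2\gamma(\ell+3)}.
$$
We have $1\le m\le p^{1/2}$, and the condition on $X$ holds because $2k-2\ge\ell$ and $2r-2=2\ell$. The first term is $X\le p^{1-2\gamma}$. Since $S\le p^{1/2}$ and $2k\le\ell+3$, the second term is at most
$$
p\left(mp^{-1/2}\right)^{1/2k}\le p^{1-2\gamma}.
$$
In the third term, the expression in parentheses is at most $2p^{-1/(2\ell)}$. As $1/(2\ell r)=2\gamma(\ell+4)$, this term is at most
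$$
p^{1+2\gamma(\ell+3)-2\gamma(\ell+4)+o(1)}=p^{1-2\gamma+o(1)}.
$$

The bound of Corollary~\ref{cor:sqrt} follows from~\eqref{eq:triv} if $S\le p^{7/16}$. Otherwise we apply Theorem~\ref{thm:general} with
$$
k=2,\qquad r=3,\qquad m=S^{6/11}p^{3/22}.
$$
Then $m\ge p^{1/4}$, and we obtain
$$
\Delta_\chi(\cI,\cS)\ll p^{1/2}+p^{5/8}S^{1/2}m^{1/4}+p^{3/4+o(1)}Sm^{-2/3}\le S^{7/11}p^{29/44+o(1)}.
$$

If $\cT\subseteq\cI$ and the weights satisfy~\eqref{eq:weights}, then extending $\bbeta$ by zero gives
\begin{equation}\label{eq:W Delta}
\left(\frac{|W_\chi(\cT,\cS;\balpha,\bbeta)|}{ST}\right)^2\le\frac{\Delta_\chi(\cI,\cS)}{ST}.
\end{equation}
For $S,T\ge p^{29/60+\eps}$ the right hand side is at most $p^{-15\eps/11+o(1)}$, which proves the last assertion.

\subsection{Proof of Theorem~\ref{thm:Paley}}

Suppose that $\cT\subseteq\{a+dx:1\le x\le X\}$, where $d\in\F_p^*$ and $X\le p^{1-\eps}$. Since
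$$
\chi(s+a+dx)=\chi(d)\chi\left(\frac{s+a}d+x\right),
$$
we may assume that $\cT\subseteq\cI=[1,X]$.

Let $\ell=\lceil1/\eps\rceil$, so that $\ell\ge2$ and $X\le p^{1-1/\ell}$. From $\ell<1/\eps+1$ and $\eps\le1/2$ we see that
$$
4\ell(\ell+1)(\ell+4)<4\cdot\frac3{2\eps}\cdot\frac2\eps\cdot\frac7{2\eps}=\frac{42}{\eps^3}.
$$
Thus the number $\gamma$ of Corollary~\ref{cor:uncert} satisfies $\gamma>2c$.

We split $\cS$ into $O(1+Sp^{-1/2})$ parts with at most $p^{1/2}$ elements each. By~\eqref{eq:subadd} and Corollary~\ref{cor:uncert},
$$
\frac{\Delta_\chi(\cI,\cS)}{ST}\le p^{1-2\gamma+o(1)}\left(\frac1{ST}+\frac1{p^{1/2}T}\right)\le p^{2c-2\gamma+o(1)}\ll p^{-2c}.
$$
The result now follows from~\eqref{eq:W Delta}.

\subsection{Proof of Corollary~\ref{cor:doubling}}

Let $\#\cH=\eta p$, so that $\eta\le p^{-\eps}$. By the rectification theorem of Green and Ruzsa~\cite{GrRu}, if $\#(\cH+\cH)\le K\#\cH$ and $\eta$ is sufficiently small in terms of $K$, then $\cH$ lies in an arithmetic progression of length
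$$
O\left(\eta^{1/(4K^2)}(\log(1/\eta))^{1/2}\,p\right).
$$
For large $p$ this is at most $p^{1-\eps/(5K^2)}$. It remains to apply Theorem~\ref{thm:Paley} with $\eps/(5K^2)$ in place of $\eps$.

\end{document}
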